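\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}

\title{Doubly Robust Inference for General Parameters:\\ A Necessary and Sufficient Condition, with\\ Applications to Missing Outcome Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An estimator provides doubly robust inference if it gives valid confidence intervals of length $n^{-1/2}$ whenever one of two nuisance parameters is modelled correctly, the other being arbitrary. Such estimators have been constructed for particular parameters. We determine for which parameters they exist. For smooth parameters that average a functional of a conditional distribution over covariates, there are only two possibilities. If the functional is affine on the convex hull of each level set of each nuisance parameter, then, for any working models with finite entropy integrals, a single estimator is uniformly $n^{1/2}$-consistent and asymptotically efficient on their union. Otherwise, no estimator is uniformly consistent, even under a working model with two elements. For two real-valued nuisance functions and discrete responses we find the local form of all nondegenerate solutions: they are generalized eigenvalues of $2\times2$ matrices of conditional means. This gives the known bilinear class and exactly one further class. The estimator behind the positive result is an online one-step estimator whose successive biases are made to cancel. It also provides doubly robust inference for means under general coarsening at random, including right censoring and non-monotone missingness.
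\end{abstract}

\section{Introduction}

When outcomes are missing in a randomized trial, adjusted estimators of a treatment-specific mean involve two nuisance parameters: the outcome regression and the probability of being observed. A doubly robust estimator is consistent if either is estimated consistently. Its confidence interval has no such protection. If one nuisance parameter is estimated badly and the other data-adaptively, the bias is usually of larger order than the standard error.

\citet{vdl2014}, \citet{benkeser2017} and \citet{diaz2017} proposed to remove this bias, or drift, by additional targeting. Later work simplified the approach and extended it to linear functionals of a regression \citep{dukes2024,bonvini2024,vdl2024}. These methods need regularity of certain regressions on the fitted values. Some extra assumption is unavoidable, because convergence rates of the fits alone do not suffice \citep{balakrishnan2023,jin2024}. Another line of work uses the class that contains the nuisance parameter. \citet{hirshberg2021} estimate linear functionals efficiently when the regression lies in a convex Donsker class. \citet{gu2026a} and \citet{gu2026b} allow general classes, and \citet{hu2026} give matching lower bounds in the partially linear model.

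Each of these results starts from an estimating function with a special algebraic form. A more basic question, raised by \citet{robins2001}, is for which problems doubly robust estimators exist at all. Convexity is known to produce doubly robust estimating functions \citep{robins2000,vdlrobins2003,ying2024}, and \citet{rotnitzky2021} characterized the influence functions whose bias has a prescribed product form. These results do not say when inference is possible with data-adaptive nuisance estimation, nor what estimators of other kinds can achieve.

We answer the question for smooth parameters that are averages over covariate strata. Theorem~\ref{theo:char} gives a necessary and sufficient condition, which concerns only the level sets of the nuisance parameters. Theorem~\ref{theo:class} solves this condition for two real-valued nuisance functions, and finds a class of doubly robust parameters outside the bilinear class of \citet{robins2008}. Sufficiency follows from Theorem~\ref{theo:est}, which applies to any smooth parameter in any dominated model. It shows that only the non-convex part of a model needs to have small entropy. Theorem~\ref{theo:car} applies this to coarsening at random.

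The proofs draw on several existing ideas. The impossibility argument is the mixture construction of \citet{robins1997}. The classification adapts the classical proof that a doubly ruled surface is a quadric \citep{hilbert1952}. The estimator combines online one-step estimation \citep{vdllendle2014} with exploration by optimization, a technique from sequential decision making \citep{lattimore2021,foster2022,xu2023}, and with a chaining of information in the spirit of \citet{asadi2018}. For linear functionals, estimation over finite unions of convex sets was studied by \citet{cai2004}.

Section~\ref{sec:app} introduces the problem and two examples, and Section~\ref{sec:existing} reviews the drift of standard estimators. Section~\ref{sec:char} contains the characterization and the classification. Section~\ref{sec:est} presents the estimator, Section~\ref{sec:car} treats coarsened data, and Section~\ref{sec:disc} concludes. Proofs are in the Appendix.

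\section{Illustrative Applications}\label{sec:app}

\subsection{Observed Data and Notation}

We observe an i.i.d.\ sample $O_1,\dots,O_n$, $n\ge2$, with empirical distribution $\Pn$. Its distribution belongs to a model $\M$ on a standard Borel space, dominated by a probability measure $\nu$. We write $Pf=\int f\,dP$ and $\|f\|_P^2=Pf^2$. The Hellinger distance $h$ is given by $h^2(P,P')=1-\int(dP\,dP')^{1/2}$. The target parameter is $\theta:\M\to\R$.

\begin{condition}[Smoothness]\label{c:smooth}
There are a constant $B$ and functions $f_P$ with $|f_P|\le B$ such that, for all $P,P'\in\M$,
\[
|P'f_P-\theta(P')|\le B\,h^2(P,P'),\qquad \|f_P-f_{P'}\|_P\le B\,h(P,P').
\]
\end{condition}

Then $D_P=f_P-\theta(P)$ is an influence function of $\theta$. It is the efficient one when $\M$ is locally nonparametric at $P$. We say that $\M_0\subset\M$ \emph{admits efficient inference} if there are estimators $\hat\theta$ and $\hat\sigma^2$ such that
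\begin{enumerate}[label=(\alph*)]
\item $\sup_n\sup_{P\in\M_0}nE_P\{\hat\theta-\theta(P)\}^2<\infty$;
\item at every $P\in\M_0$, $\hat\theta-\theta(P)=\Pn D_P+o_P(n^{-1/2})$ and $\hat\sigma^2\to PD_P^2$ in probability.
\end{enumerate}
Property (a) gives intervals of length $O(n^{-1/2})$ with coverage guaranteed uniformly over $\M_0$. Property (b) gives asymptotically exact Wald intervals wherever $PD_P^2>0$.

\subsection{Stratified Parameters and Working Models}\label{sec:strat}

Let $O=(W,Z)$, where $W$ is a vector of baseline variables. Let $\K$ be a dominated convex set of distributions for $Z$. In a \emph{stratified model}, the conditional distribution $\kappa_P(w)$ of $Z$ given $W=w$ is an arbitrary measurable function with values in $\K$. The distribution of $W$ ranges over a dominated convex set that contains an atomless distribution $\nu_W$. The target is
\[
\theta(P)=E_P\,\tau\{\kappa_P(W)\}
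\]
for a bounded measurable functional $\tau:\K\to\R$. Condition~\ref{c:smooth} holds, for example, if $Z$ takes finitely many values and $\tau$ has a Lipschitz gradient (Appendix~\ref{a:ineq}).

A \emph{nuisance parameter} is a map $\alpha$ defined on $\K$, with values in any set. For a function $a(w)$, the \emph{fibre} of $a$ is the set of $P\in\M$ with $\alpha\{\kappa_P(W)\}=a(W)$ almost surely. A \emph{working model} for $\alpha$ is the union of the fibres of a given class of functions. It leaves everything other than $\alpha$ unrestricted.

Let $N(\epsilon)$ be the least number of fibres such that every distribution in the working model is within Hellinger distance $\epsilon$ of one of them. The working model has a \emph{finite entropy integral} if
\begin{equation}\label{eq:dudley}
\int_0^1\{\log N(\epsilon)\}^{1/2}\,d\epsilon<\infty .
\end{equation}
Only the modelled nuisance function has to be covered. If it is a probability bounded away from zero and one, as in the first example below, the usual covering numbers in supremum norm may be used. Covering numbers in $L_2(\nu_W)$ suffice if the densities of $W$ are uniformly bounded. Thus \eqref{eq:dudley} allows H\"older smoothness above half the dimension. With bounded densities it also allows the classes of bounded sectional variation used by the highly adaptive lasso \citep{bibaut2019}.

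\subsection{Two Examples from Randomized Trials}

Let $A$ be the treatment arm, and let $M$ indicate that a binary outcome $Y$ is observed.

\begin{example}[Treatment-specific mean]\label{ex:mean}
Put $\Delta=AM$ and $Z=(\Delta,\Delta Y)$. Let $\K$ be the set on which $g=\kappa(\Delta=1)$ is at least some $\sigma>0$, and let $\tau=m=\kappa(Y=1\mid\Delta=1)$. This is the parameter of \citet{diaz2017} for a binary outcome. The nuisance parameters are $m$ and $g$.
\end{example}

\begin{example}[Proportion observed under both arms]\label{ex:plackett}
Let $Z=(A,M)$, with allocation probability $1/2$ and $\pi_a=\kappa(M=1\mid A=a)\in[\sigma,1-\sigma]$. Suppose that, given $W$, the potential indicators $M_1$ and $M_0$ have a specified odds ratio $\psi$. The conditional probability $\tau$ that both equal one is the admissible root of
\begin{equation}\label{eq:plackett}
\tau(1-\pi_1-\pi_0+\tau)=\psi(\pi_1-\tau)(\pi_0-\tau)
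\end{equation}
\citep{plackett1965}. Parameters of this kind occur in sensitivity analyses for principal stratification \citep{tong2025}. It is not evident whether this one is doubly robust, or with respect to what.
\end{example}

\section{Existing Estimators and the Drift Term}\label{sec:existing}

The one-step estimator based on an independent fit $\hat P$ is $\Pn f_{\hat P}$. Its error is the sum of the centred average $(\Pn-P)f_{\hat P}$ and the drift $Pf_{\hat P}-\theta(P)$. Condition~\ref{c:smooth} makes the drift negligible if $h(P,\hat P)=o_P(n^{-1/4})$. This cannot be guaranteed when one nuisance parameter is arbitrary.

Convexity gives a second way to remove the drift. Call a nonempty convex subset of $\M$ on which $\theta$ is affine a \emph{flat}. If $P$ and $\hat P$ lie in one flat and $P\ll\hat P$, the drift is zero. To see this, apply Condition~\ref{c:smooth} to $\hat P+s(P-\hat P)$, whose squared distance from $\hat P$ is $o(s)$ as $s\downarrow0$. In Example~\ref{ex:mean} the fibres of $m$ and those of $g$ are flats, which explains double robustness.

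An estimated nuisance parameter only places $\hat P$ near a flat that contains $P$. The drift is then typically of first order in the distance to that flat. We shall not try to make the drift of a single estimating function small. We use a new estimating function for each observation, chosen so that the sum of the drifts stays small.

\section{Existence of Doubly Robust Inference}\label{sec:char}

\begin{condition}[Affine level sets]\label{c:aff}
The functional $\tau$ is affine on the convex hull of every level set $\{\kappa\in\K:\alpha(\kappa)=a\}$.
\end{condition}

\begin{theorem}[Characterization]\label{theo:char}
Consider a stratified model that satisfies Condition~\ref{c:smooth}, and nuisance parameters $\alpha_1,\dots,\alpha_k$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item For each $\alpha_i$, and each working model for $\alpha_i$ given by two constant functions, $\theta$ has a uniformly consistent estimator.
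\item Each $\alpha_i$ satisfies Condition~\ref{c:aff}.
\item For all working models $\M_1,\dots,\M_k$ for $\alpha_1,\dots,\alpha_k$ with finite entropy integrals, the union $\M_1\cup\dots\cup\M_k$ admits efficient inference.
\end{enumerate}
If (ii) fails, there are a working model as in (i) and $c>0$ such that, for every $n$ and every estimator $T_n$, the supremum of $P\{|T_n-\theta(P)|\ge c\}$ over that model is at least $1/2$.
\end{theorem}

There is no intermediate case. Either an intercept-only working model already rules out uniform consistency, or efficient inference is possible over large nonparametric working models. Moreover, (ii) is checked for one nuisance parameter at a time. Protection against the failure of all but one working model requires no further structure, not even variation independence.

For two real-valued nuisance functions, Condition~\ref{c:aff} can be solved.

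\begin{theorem}[Classification]\label{theo:class}
Let $Z$ take finitely many values, and let $\kappa_0$ be in the relative interior of $\K$. Suppose that $\tau$ is $C^2$ near $\kappa_0$, with nonzero Hessian at $\kappa_0$. Let $\alpha$ and $\beta$ be real-valued and $C^1$ near $\kappa_0$, with linearly independent differentials at $\kappa_0$, and suppose that both satisfy Condition~\ref{c:aff}. Then there are $2\times2$ matrices $S(z)$ and $T$, and nonzero vectors $u=u(\alpha)$ and $v=v(\beta)$, such that near $\kappa_0$
\begin{equation}\label{eq:eig}
u^\top\{\bar S(\kappa)-\tau(\kappa)T\}=0,\qquad \{\bar S(\kappa)-\tau(\kappa)T\}v=0,\qquad u^\top Tv\ne0,
\end{equation}
where $\bar S(\kappa)=\sum_z\kappa(z)S(z)$. The directions of $u$ and $v$ are one-to-one functions of $\alpha$ and $\beta$. An uncentred influence function is
\begin{equation}\label{eq:ray}
u^\top S(Z)v\,/\,u^\top Tv .
\end{equation}
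Conversely, let $\tau(\kappa)$ be a continuous simple root of $t\mapsto\det\{\bar S(\kappa)-tT\}$. Then the directions of the left and right null vectors in \eqref{eq:eig} satisfy Condition~\ref{c:aff} on every sufficiently small convex neighbourhood.
\end{theorem}

There are therefore two kinds of parameter, according to the rank of $T$.

If $T$ has rank one, choose bases in which $T=\operatorname{diag}(1,0)$, $u=(1,a)^\top$ and $v=(1,b)^\top$. Then \eqref{eq:ray} becomes $S_{11}+aS_{21}+bS_{12}+abS_{22}$. This is the bilinear class of \citet{robins2008}, and $\tau$ is a rational function of $\kappa$.

If $T$ has rank two, we may take $T=I$. Then $\tau$ is an eigenvalue of a matrix of conditional means, and the nuisance parameters are its left and right eigenvectors. Such a parameter is not in the bilinear class. Indeed, a rational eigenvalue of a matrix of linear forms is itself a linear form, and so has zero Hessian.

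Example~\ref{ex:plackett} is of the second kind when $\psi\ne1$. Equation \eqref{eq:plackett} is $\det(\bar S-\tau T)=0$ with
\[
\bar S=\begin{pmatrix}0&\psi\pi_1\\ \pi_0&1-\pi_1-\pi_0\end{pmatrix},\qquad
T=\begin{pmatrix}-1&\psi\\1&-1\end{pmatrix},\qquad \det T=1-\psi .
\]
The null vectors are determined by $\tau/\pi_0$ and $\tau/\pi_1$. Fixing either ratio makes $\tau$ linear and turns \eqref{eq:plackett} into a linear constraint. Hence doubly robust inference is possible with respect to $P(M_1=1\mid M_0=1,W)$ and $P(M_0=1\mid M_1=1,W)$. It is impossible with respect to the margins $\pi_1$ and $\pi_0$. For if the analytic function $\tau(\pi_1,\cdot)$ were affine on an interval, its limits at $0$ and $1$ would force $\tau=\pi_1\pi_0$, and so $\psi=1$.

\section{Online One-Step Estimation with Doubly Robust Inference}\label{sec:est}

In this section $\M$ is any dominated model satisfying Condition~\ref{c:smooth}. It need not be stratified or convex. The estimator takes as input a \emph{library}, that is, a sequence of flats $\C_1,\C_2,\dots$. It also uses a sequence $P_1^\circ,P_2^\circ,\dots$ that is dense in $(\M,h)$, which exists by separability. Put $L=\lceil\log_2n\rceil$, $N_l=2^{2^l}$ and $\gamma_l=(2^l/n)^{1/2}$, and define
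\[
e_l(P)=\min_{j\le N_l}h(P,\C_j),\qquad
\Gamma_n(P)=\sum_{l=0}^L\gamma_l\min\{\gamma_l,e_l(P)\},\qquad
\rho_n(P)=\min_{k\le n}h(P,P_k^\circ).
\]
Note that $\rho_n(P)\le1$, and that $\rho_n(P)\to0$ for every $P\in\M$.

The estimator is defined by the following algorithm. The first two steps do not use the data. The constant $C_0$ depends only on $B$ and is given by Lemma~\ref{l:dual}.

\begin{enumerate}[label=Step~\arabic*., align=left, leftmargin=*]
\item \emph{Approximate each distribution by flats.} For $P\in\M$, let $l_1\le L$ be the first $l$ with $e_l(P)\le\gamma_l$. For $l_1\le l\le L$, let $b_l$ be the largest $b\in\{0,\dots,L\}$ with $e_l(P)\le2^{-b}\gamma_l$, and put $\eta_l=2^{-b_l}\gamma_l$. Choose $j_l\le N_l$ and $\Pi_l\in\C_{j_l}$ with $h(P,\Pi_l)\le2\eta_l$. Choose $k\le n$ with $h(P,P_k^\circ)=\rho_n(P)$.

\item \emph{Define losses and labels.} A state is a pair $x=(P,s)$ with $P\in\M$ and $s\in\{-1,0,1\}$. Its loss is
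\[
\ell_x(f)=\begin{cases}s\{\theta(P)-Pf\}-C_0\{\Gamma_n(P)+1/n\},&s\ne0,\\ \|f-f_P\|_P^2-C_0\rho_n(P)^2,&s=0.\end{cases}
\]
Each state has labels $J_c(x)$, where $c=0$ or $c=(l,b)$ with $0\le l<L$ and $0\le b\le L$. Each index $c$ has a price $\lambda_c$, and a probability vector $w_c^1$ of initial weights on the values of $J_c$.
\begin{itemize}
\item $J_0(x)$ is $(s,j_{l_1})$ if $s\ne0$, and $(0,k)$ if $s=0$. The initial weight of $(s,j)\in\{-1,0,1\}\times\{1,\dots,N_L\}$ is proportional to $j^{-2}$. The price is $\lambda_0=C_0$.
\item $J_{l,b}(x)$ is $(s,j_l,j_{l+1})$ if $s\ne0$, $l\ge l_1$ and $b=b_l$, and is $*$ otherwise. The initial weights put mass $1/2$ on $*$ and are uniform on $\{-1,1\}\times\{1,\dots,N_{l+1}\}^2$. The price is $\lambda_{l,b}=C_02^{-b}$.
\end{itemize}

\item \emph{Choose an estimating function.} At time $t$, given the weights $w_c^t$, find a function $f_t$ with $|f_t|\le B$ and probability vectors $u_c^t(\cdot\,,o)$, measurable in $o$, such that every state $x=(P,s)$ satisfies
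\begin{equation}\label{eq:feas}
\ell_x(f_t)+4\sum_c\lambda_c\left[\int\frac{w_c^t\{J_c(x)\}}{v_c^t\{J_c(x),o\}}\,dP(o)-1\right]\le0,\qquad v_c^t=\frac{w_c^t+u_c^t}2 .
\end{equation}
This is a convex feasibility problem, and Lemma~\ref{l:seq} shows that it has a solution.

\item \emph{Update and iterate.} Observe $O_t$. Let $w_c^{t+1}$ be the first rational probability vector, in a fixed enumeration, that is coordinatewise at least $(1-1/n)v_c^t(\cdot\,,O_t)$. Repeat Steps 3 and 4 for $t=1,\dots,n$.

\item \emph{Compute the estimator.} Put
\[
\hat\theta=\frac1n\sum_{t=1}^nf_t(O_t),\qquad \hat\sigma^2=\frac1n\sum_{t=1}^n\{f_t(O_t)-\hat\theta\}^2 .
\]
\end{enumerate}

The rounding in Step 4 serves only to ensure measurability: we fix one solution of \eqref{eq:feas} for each of the countably many rational weight arrays. Inequality \eqref{eq:feas} says that $f_t$ may be biased under $P$ only if the labels of $P$ are expected to gain weight. Weights cannot exceed one, so the total bias is bounded.

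\begin{theorem}[Doubly robust asymptotic linearity]\label{theo:est}
Assume Condition~\ref{c:smooth}. There is a constant $C$, depending only on $B$, such that for every library, every $n\ge2$ and every $P\in\M$,
\begin{equation}\label{eq:main}
\big[E_P\{\hat\theta-\theta(P)-\Pn D_P\}^2\big]^{1/2}\le C\left\{\Gamma_n(P)+\frac{\rho_n(P)}{\sqrt n}+\frac{\log n}n\right\}.
\end{equation}
For every $\delta\in(0,1)$, with probability at least $1-\delta$,
\begin{equation}\label{eq:tail}
|\hat\theta-\theta(P)|\le B\left\{\frac{2\log(4/\delta)}n\right\}^{1/2}+C\left\{\Gamma_n(P)+\frac{\log n\,\log(4/\delta)}n\right\}.
\end{equation}
If $\Gamma_n(P)\to0$, then $\hat\sigma^2\to PD_P^2$ in probability.
\end{theorem}

\begin{corollary}\label{cor}
Assume Condition~\ref{c:smooth}. Suppose that each of $\M_1,\dots,\M_k\subset\M$ can be covered to accuracy $\epsilon$ by $N(\epsilon)$ flats, where $N$ satisfies \eqref{eq:dudley}. Then, for a suitable library, $\Gamma_n=o(n^{-1/2})$ uniformly on $\M_1\cup\dots\cup\M_k$, and this union admits efficient inference.
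\end{corollary}

The analyst need not know which working model holds. The size of the individual flats plays no role in $\Gamma_n$.

\begin{remark}[Size of the drift]
If $\log N(\epsilon)=O(\epsilon^{-r})$ with $r<2$, then $e_l=O(2^{-l/r})$ and $\Gamma_n=O(n^{-2/(2+r)})$. This is the square of the usual rate for estimating the modelled nuisance function. The threshold $r=2$ cannot be raised. In Example~\ref{ex:mean}, if one nuisance function has H\"older smoothness below half the dimension and the other is arbitrary, the lower bound of \citet{robins2009} excludes the rate $n^{-1/2}$.
\end{remark}

\section{Coarsening at Random}\label{sec:car}

Let $X$ be the full data and $O$ its observed coarsening. The baseline variables $W$ are a function of $X$ and also of $O$. On an observed event $\{\Delta=1\}$, $X$ is a function of $O$. The target is $\theta=E(Y)$, where $Y\in[0,1]$ is a function of $X$.

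We use the dominated form of coarsening at random \citep{gill1997}. Relative to a fixed joint distribution $R$, the density of $(X,O)$ is $p(W)q(X)g(O)$. Here $p>0$ is the density of $W$, $q>0$ is the conditional density of $X$ given $W$, and the mechanism $g\ge0$ satisfies $E_R\{g(O)\mid X\}=1$. Let $p$ range over a convex set. Let $q$ range over a set closed under convex combinations with weights that depend on $W$. Let $g$ range over all mechanisms with $P(\Delta=1\mid X)\ge\sigma$, for a fixed $\sigma>0$. Write $Q$ for the distribution of $X$ and $P_{Q,g}$ for that of $O$.

Define the operators $A_Q\varphi=E\{\varphi(X)\mid O\}$ and $B_gf=E\{f(O)\mid X\}$. The first does not depend on $g$, and the second does not depend on $Q$. The operator $B_gA_Q$ is self-adjoint on $L_2(Q)$, and its quadratic form satisfies
\[
\|A_Q\varphi\|_P^2\ge E\{\Delta\varphi(X)^2\}\ge\sigma\|\varphi\|_Q^2 .
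\]
Hence $B_gA_Q\varphi=Y$ has a unique solution $\varphi_P$. The function $f_P=A_Q\varphi_P$ is the uncentred efficient influence function of the unrestricted model \citep{robins1994,vdlrobins2003}. In general it has no closed form.

\begin{theorem}[Coarsened data]\label{theo:car}
Suppose that $\|\varphi_P\|_\infty\le B_0$ for all $P\in\M$. Then Condition~\ref{c:smooth} holds, and the fibres obtained by fixing $g$ or by fixing $q$ are flats. Consequently, the union of a working model for $g$ and a working model for $q$, both with finite entropy integrals, admits efficient inference. A bound $B_0$ exists in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item The data are right censored, in discrete or continuous time, possibly with time-dependent covariates.
\item $X=(W,X_1,\dots,X_d)$ and $O=(W,S,X_S)$, where the set $S\subset\{1,\dots,d\}$ of observed coordinates may follow any pattern. Under $R$ the variables $W,X_1,\dots,X_d,S$ are independent, and $1/c\le q\le c$ for a constant $c$.
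\end{enumerate}
\end{theorem}

In case (b), coherent models for the missingness mechanism are hard to specify \citep{sun2018}. Theorem~\ref{theo:car} gives efficient inference without one, provided the working model for $q$ is correct. Recent work under this form of missingness obtains nonparametric convergence rates for the full-data distribution \citep{cherief2026,zou2026}.

\section{Concluding Remarks}\label{sec:disc}

For smooth stratified parameters, the existence of doubly robust inference is decided by the level sets of the nuisance parameters. Example~\ref{ex:plackett} shows that the natural parametrization can fail this test while another passes it. Theorem~\ref{theo:class} indicates how to find the right one.

The results have limits. The estimator solves very large convex problems, so it shows what is statistically attainable but is not a practical algorithm. Condition~\ref{c:smooth} requires bounded influence functions, and hence strict positivity in the examples. The Wald interval is shown to be exact at each fixed distribution, whereas uniform coverage uses the more conservative bound \eqref{eq:tail}. The classification is local and covers real-valued nuisance functions only. Finally, \eqref{eq:dudley} is not claimed to be necessary for each individual working model. We do not know whether, in Example~\ref{ex:mean}, two arbitrary working models that separately allow the rate $n^{-1/2}$ always allow it on their union.

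\appendix
\section{Proofs}

\subsection{Hellinger Inequalities}\label{a:ineq}

We use that $h$ is a metric, that it decreases under marginalization, and that $h^2$ is jointly convex. For densities $p$ and $p'$, the identity $p'-p=2\sqrt p(\sqrt{p'}-\sqrt p)+(\sqrt{p'}-\sqrt p)^2$ gives
\begin{equation}\label{eq:H1}
|(P'-P)\phi|\le2\sqrt2\,h(P,P')\|\phi\|_P+2\|\phi\|_\infty h^2(P,P').
\end{equation}
Let $|\phi|\le1$. Let $a$ and $a'$ be its conditional means, given a common $\sigma$-field, under distributions $\mu$ and $\mu'$, both chosen to be bounded by one. Then $\|a'-a\|_{\mu'}^2=(\mu'-\mu)\{(a'-a)(\phi-a)\}$. By \eqref{eq:H1}, this is at most $4\sqrt2\,h\|a'-a\|_{\mu'}+8h^2$, where $h=h(\mu,\mu')$. Hence
\begin{equation}\label{eq:H2}
\|a'-a\|_{\mu'}\le7h(\mu,\mu').
\end{equation}

Suppose that $Z$ takes finitely many values and $\tau$ has a Lipschitz gradient. Take $f_P(w,z)=\tau(\kappa)+\nabla\tau(\kappa)^\top(\delta_z-\kappa)$, where $\kappa=\kappa_P(w)$ and $\delta_z$ is the point mass at $z$. Then $|P'f_P-\theta(P')|$ and $\|f_P-f_{P'}\|_{P'}^2$ are bounded by a constant times $E_{P'}|\kappa_P(W)-\kappa_{P'}(W)|^2$. Thus \eqref{eq:H2} gives Condition~\ref{c:smooth}.

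\subsection{Theorem~\ref{theo:char}}

That (iii) implies (i) is immediate, since a working model with two elements has $N(\epsilon)\le2$.

Assume (ii). Let $P_1,\dots,P_r$ belong to one fibre, and let $P=\sum_is_iP_i$ be a mixture, which belongs to $\M$. Then $\kappa_P(w)=\sum_is_i(w)\kappa_{P_i}(w)$, where $s_i(w)=s_i\,(dP_{i,W}/dP_W)(w)$. For almost every $w$, the $\kappa_{P_i}(w)$ with $s_i(w)>0$ lie in one level set. By Condition~\ref{c:aff}, $\tau\{\kappa_P(w)\}=\sum_is_i(w)\tau\{\kappa_{P_i}(w)\}$. Integrating gives $\theta(P)=\sum_is_i\theta(P_i)$. So the convex hull of each nonempty fibre is a flat, and Corollary~\ref{cor} gives (iii).

Suppose that (ii) fails for $\alpha$. Then there are $\kappa_1,\dots,\kappa_r$ with a common value $a$ of $\alpha$, and a convex combination $\bar\kappa=\sum_is_i\kappa_i$, such that
\[
3c:=\Big|\tau(\bar\kappa)-\sum_is_i\tau(\kappa_i)\Big|>0 .
\]
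Consider the working model given by the constants $a$ and $\alpha(\bar\kappa)$. It contains $\bar P=\nu_W\otimes\bar\kappa$. Partition the range of $W$ into $J$ cells of equal $\nu_W$-probability. Independently for each cell, choose $\kappa_i$ with probability $s_i$ and use it as the conditional distribution on that cell. With $W\sim\nu_W$, this defines a random element $P_\omega$ of the working model.

Given $W_1,\dots,W_n$ in distinct cells, the responses have the same distribution under the mixture of the $P_\omega^n$ as under $\bar P^n$. The total variation distance between the two is therefore at most $n^2/J$. Also $\theta(\bar P)=\tau(\bar\kappa)$, whereas $\theta(P_\omega)\to\sum_is_i\tau(\kappa_i)$ in probability as $J\to\infty$. Hence, for any $T_n$,
\[
\bar P\{|T_n-\theta(\bar P)|\ge c\}+E_\omega P_\omega\{|T_n-\theta(P_\omega)|\ge c\}\ge1-o(1)\qquad(J\to\infty).
\]
This proves the last assertion and shows that (i) fails.\qed

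\subsection{Theorem~\ref{theo:class}}

\emph{The level sets are hyperplanes.} Work in the affine hull of $\K$. Choose affine coordinates centred at $\kappa_0$ in which the differentials of $\alpha$ and $\beta$ at $\kappa_0$ are the first two coordinates. Let $U\subset\K$ be a small open cube about $\kappa_0$ on which the Hessian of $\tau$ is nowhere zero. Then $\tau$ is not affine on any nonempty open subset of $U$.

For $a$ near $\alpha(\kappa_0)$, the set $\{\alpha=a\}\cap U$ is the graph of a function giving the first coordinate in terms of the others, over the whole cross-section of $U$. By Condition~\ref{c:aff}, its convex hull has empty interior. It therefore lies in a hyperplane $H_a$, and, being a graph, equals $H_a\cap U$. Likewise $\{\beta=b\}\cap U=H_b'\cap U$ for a hyperplane $H_b'$. Restrict $a$ and $b$ to open intervals about $\alpha(\kappa_0)$ and $\beta(\kappa_0)$ so small that $H_a$ and $H_b'$ always cross transversally within $U$.

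\emph{Two families of planes.} Let $V_a$ be the vector space of pairs $(\phi,c)$, with $\phi$ an affine function and $c\in\R$, such that $\phi=c\tau$ on $H_a\cap U$. Since $\tau$ is affine there, $V_a$ has dimension two. Define $V_b'$ in the same way. If $\kappa\in H_a\cap H_b'\cap U$, the tangent affine function $\phi_\kappa$ of $\tau$ at $\kappa$ agrees with $\tau$ on both level sets. So $(\phi_\kappa,1)\in V_a\cap V_b'$. Since $H_a\ne H_b'$, we have $V_a\ne V_b'$, and the intersection is the line spanned by $(\phi_\kappa,1)$.

Next we show that $V_a\cap V_{a'}=\{0\}$ for $a\ne a'$. Let $(\phi,c)$ belong to both. For each $b$, the function $\phi-c\tau$ is affine on $H_b'\cap U$. It vanishes on the intersections of this set with $H_a$ and with $H_{a'}$, which are nonempty, disjoint and of codimension one. It therefore vanishes on $H_b'\cap U$. Letting $b$ vary, we get $\phi=c\tau$ on an open set. This forces $c=0$, and then $\phi=0$. In the same way, $V_b'\cap V_{b'}'=\{0\}$ for $b\ne b'$.

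\emph{The tensor structure.} Fix distinct $a_1,a_2,a_3$, and let $V=V_{a_1}\oplus V_{a_2}$. Each $V_b'$ is spanned by its intersections with $V_{a_1}$ and $V_{a_2}$, so it lies in $V$. Each $V_a$ is spanned by its intersections with two of the $V_b'$, so it also lies in $V$. The plane $V_{a_3}$ is the graph of an isomorphism from $V_{a_1}$ to $V_{a_2}$. We may therefore identify $V$ with $\R^2\otimes\R^2$ in such a way that
\[
V_{a_1}=(1,0)\otimes\R^2,\qquad V_{a_2}=(0,1)\otimes\R^2,\qquad V_{a_3}=(1,1)\otimes\R^2 .
\]
The plane $V_b'$ is spanned by some $(1,0)\otimes v$ and $(0,1)\otimes v'$. It meets $V_{a_3}$, so $v'$ is proportional to $v$. Thus $V_b'=\R^2\otimes v(b)$, and the $v(b)$ are pairwise linearly independent.

Fix distinct $b_1,b_2,b_3$. The plane $V_a$ is spanned by some $u_1\otimes v(b_1)$ and $u_2\otimes v(b_2)$, and it contains a nonzero $u\otimes v(b_3)$. Both coefficients of $v(b_3)$ in the basis $v(b_1),v(b_2)$ are nonzero, so $u_1$ and $u_2$ are proportional to $u$. Thus $V_a=u(a)\otimes\R^2$, and the $u(a)$ are pairwise linearly independent.

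The identification is linear, so the pair corresponding to $u\otimes v$ has the form $(u^\top\bar S(\cdot)v,\;u^\top Tv)$ for a constant matrix $T$ and an affine matrix function $\bar S$. Any such $\bar S$ can be written as $\sum_z\kappa(z)S(z)$. The definitions of $V_a$ and $V_b'$ now give the two equations in \eqref{eq:eig}. Finally, $(\phi_\kappa,1)$ is proportional to $u(a)\otimes v(b)$. This gives $u^\top Tv\ne0$ and \eqref{eq:ray}.

\emph{Converse.} At a simple root the matrix $\bar S-\tau T$ has rank one, and the derivative of the determinant in $t$ is a nonzero multiple of $u^\top Tv$. Let $\kappa_1,\dots,\kappa_r$, all close to a given point, share the left null vector $u$. For a convex combination $\bar\kappa=\sum_is_i\kappa_i$,
\[
u^\top\Big\{\bar S(\bar\kappa)-\sum_is_i\tau(\kappa_i)T\Big\}=0 .
\]
So $\sum_is_i\tau(\kappa_i)$ is a root at $\bar\kappa$. By local uniqueness of a simple root, it equals $\tau(\bar\kappa)$. The argument for $v$ is the same.\qed

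\subsection{Theorem~\ref{theo:est}}

Here $\lesssim$ hides constants that depend only on $B$. For $l\ge l_1$ we have $e_l\le\gamma_{l_1}\le\gamma_l$ and $e_l\le\eta_l\le2e_l+2^{-L}\gamma_l$. Also $\gamma_{l_1}^2\le2\Gamma_n+1/n$, since either $l_1=0$ or $e_{l_1-1}>\gamma_{l_1-1}$. It follows that
\begin{equation}\label{eq:eta}
\eta_{l+1}\le4\eta_l,\qquad \sum_{l=l_1}^L2^{-b_l}\lesssim1,\qquad \gamma_{l_1}^2+\sum_{l=l_1}^L\eta_l\gamma_l\lesssim\Gamma_n(P)+\frac1n .
\end{equation}

Let $\mu$ be a finitely supported distribution of a random state $x=(P,s)$, and write $\E$ for expectation under $\mu$. Put
\[
\bar P=\E P,\qquad \bar P_c=\E\{P\mid J_c(x)\},\qquad I_c=\E\,h^2(\bar P_c,\bar P).
\]
These mixtures need not belong to $\M$.

\begin{lemma}\label{l:dual}
If $C_0$ is large enough, depending only on $B$, then for every such $\mu$ there is $P_*\in\M$ with $\E\,\ell_x(f_{P_*})\le\sum_c\lambda_cI_c$.
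\end{lemma}

\begin{proof}
Let $\Pi^\circ$ be $\Pi_{l_1}$ if $s\ne0$, and $P_k^\circ$ if $s=0$. Put $r=h(P,\Pi^\circ)$. Then $r\le2\gamma_{l_1}$ in the first case and $r=\rho_n(P)$ in the second. Given $J_0$, the distribution $\Pi^\circ$ stays in one flat or is constant, so $\bar\Pi=\E(\Pi^\circ\mid J_0)$ belongs to $\M$.

Let $P_*$ be the value of $\bar\Pi$ nearest to $\bar P$. Put $d_*=h(P_*,\bar P)$ and $f=f_{P_*}$. By convexity, $\E h^2(\bar\Pi,\bar P_0)\le\E r^2$. The triangle inequality gives
\begin{equation}\label{eq:top}
d_*^2+\E h^2(\bar\Pi,P_*)\lesssim\E h^2(\bar\Pi,\bar P)\lesssim\E r^2+I_0 .
\end{equation}

For states with $s=0$, Condition~\ref{c:smooth} gives
\begin{equation}\label{eq:s0}
\|f-f_P\|_P^2\lesssim r^2+h^2(\bar\Pi,P_*).
\end{equation}

For states with $s\ne0$, write $G(\Pi',\Pi)=\theta(\Pi')-\theta(\Pi)-(\Pi'-\Pi)f$. Then
\begin{equation}\label{eq:chain}
\theta(P)-Pf=\{\theta(\Pi^\circ)-\Pi^\circ f\}+\sum_{l=l_1}^{L-1}G(\Pi_{l+1},\Pi_l)+G(P,\Pi_L).
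\end{equation}
For $\Pi,\Pi'\in\M$ we have $G(\Pi',\Pi)=\{\theta(\Pi')-\Pi'f_\Pi\}+(\Pi'-\Pi)(f_\Pi-f)$. By Condition~\ref{c:smooth} and \eqref{eq:H1},
\begin{equation}\label{eq:G}
|G(\Pi',\Pi)|\lesssim h^2(\Pi,\Pi')+h(\Pi,\Pi')\,h(\Pi,P_*).
\end{equation}
We bound the three parts of \eqref{eq:chain} in turn.

The label $J_0$ fixes $s$ and a flat containing $\Pi^\circ$. Since $\theta$ is affine on that flat,
\[
\E[s\{\theta(\Pi^\circ)-\Pi^\circ f\}\mid J_0]=s\{\theta(\bar\Pi)-\bar\Pi f\}\le Bh^2(\bar\Pi,P_*).
\]

Next condition on a value of $J_{l,b}$ other than $*$. This fixes $s$, the flats containing $\Pi_l$ and $\Pi_{l+1}$, and the number $\eta_l=2^{-b}\gamma_l$. The conditional means $\Pi$ and $\Pi'$ of $\Pi_l$ and $\Pi_{l+1}$ belong to these flats. The conditional mean of $sG(\Pi_{l+1},\Pi_l)$ is therefore $sG(\Pi',\Pi)$. By convexity and \eqref{eq:eta}, $h(\Pi,\bar P_{l,b})\le2\eta_l$ and $h(\Pi',\bar P_{l,b})\le8\eta_l$. Thus \eqref{eq:G} gives
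\[
|G(\Pi',\Pi)|\lesssim\eta_l^2+\eta_l\{h(\bar P_{l,b},\bar P)+d_*\}
\lesssim\eta_l\gamma_l+2^{-b}\{h^2(\bar P_{l,b},\bar P)+d_*^2\}.
\]
Each term of the sum in \eqref{eq:chain} corresponds to exactly one $(l,b)$ with $J_{l,b}\ne*$. After summing and averaging, the coefficient of $d_*^2$ is at most $\E\sum_l2^{-b_l}\lesssim1$.

Finally, \eqref{eq:G} and $h\le1\le\gamma_L$ give $|G(P,\Pi_L)|\lesssim\eta_L\gamma_L$.

Combine these bounds with \eqref{eq:eta}, \eqref{eq:top} and \eqref{eq:s0}. We obtain
\begin{multline*}
\E\big[s\{\theta(P)-Pf\}+1_{\{s=0\}}\|f-f_P\|_P^2\big]\\
\lesssim\E\big[1_{\{s\ne0\}}\{\Gamma_n(P)+1/n\}+1_{\{s=0\}}\rho_n(P)^2\big]+I_0+\sum_{l,b}2^{-b}I_{l,b}.
\end{multline*}
Take $C_0$ to be the implied constant.
\end{proof}

\begin{lemma}\label{l:seq}
Problem \eqref{eq:feas} has a solution for all positive weights. Let $\Lambda=\sum_c\lambda_c$. For every state $x=(P,s)$, with probability at least $1-\delta$ under $P$,
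\begin{equation}\label{eq:regret}
\sum_{t=1}^n\ell_x(f_t)\le4\sum_c\lambda_c\log\frac4{w_c^1\{J_c(x)\}}+4\Lambda\log\frac1\delta .
\end{equation}
\end{lemma}

\begin{proof}
The admissible $(f,u)$ form a convex, weakly compact subset of a finite product of copies of $L_2(\nu)$. For each $x$, the left side of \eqref{eq:feas} is convex in $(f,u)$. It is norm continuous by dominated convergence, since $w/v\le2$, and hence weakly lower semicontinuous. By the minimax theorem \citep{fan1953}, it suffices to satisfy \eqref{eq:feas} on average under each finitely supported $\mu$.

Take $f=f_{P_*}$ from Lemma~\ref{l:dual}. Take $u_c(\cdot\,,o)$ to be the posterior distribution of $J_c$ given $O=o$, when $x\sim\mu$ and $O\sim P$. Let $\xi_c$ be the joint distribution of $(J_c,O)$, and let $\mu_c$ be its first marginal. Since $2w/(w+u)\le(w/u)^{1/2}$,
\[
\int\frac{w_c(j)}{v_c(j,o)}\,d\xi_c(j,o)\le\int\left\{\frac{w_c(j)}{u_c(j,o)}\right\}^{1/2}d\xi_c(j,o)=1-h^2(\xi_c,w_c\otimes\bar P).
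\]
On the other hand,
\[
I_c^{1/2}=h(\xi_c,\mu_c\otimes\bar P)\le h(\xi_c,w_c\otimes\bar P)+h(w_c,\mu_c)\le2h(\xi_c,w_c\otimes\bar P).
\]
So the average of the bracket in \eqref{eq:feas} is at most $-I_c/4$. Lemma~\ref{l:dual} now proves feasibility.

Fix $x$, write $j_c=J_c(x)$, and put
\[
\zeta_t=\sum_c\frac{\lambda_c}\Lambda\,\frac{w_c^t(j_c)}{v_c^t(j_c,O_t)} .
\]
By \eqref{eq:feas}, the conditional mean of $\zeta_t$ given the past is at most $1-\ell_x(f_t)/(4\Lambda)\le\exp\{-\ell_x(f_t)/(4\Lambda)\}$. Therefore $\prod_t\zeta_t\exp\{\ell_x(f_t)/(4\Lambda)\}$ has expectation at most one. By Step 4,
\[
\prod_{t=1}^n\frac{w_c^t(j_c)}{v_c^t(j_c,O_t)}\ge\Big(1-\frac1n\Big)^n\frac{w_c^1(j_c)}{w_c^{n+1}(j_c)}\ge\frac{w_c^1(j_c)}4 .
\]
The inequality of arithmetic and geometric means gives $\prod_t\zeta_t\ge\prod_c\{w_c^1(j_c)/4\}^{\lambda_c/\Lambda}$. Markov's inequality yields \eqref{eq:regret}.
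\end{proof}

We now prove the theorem. We have $\Lambda\lesssim\log n$. For $s\ne0$, the sum on the right of \eqref{eq:regret} is at most a constant times
\[
2^{l_1}+\sum_{l=l_1}^{L-1}2^{-b_l}2^l+\Lambda=n\Big(\gamma_{l_1}^2+\sum_{l=l_1}^{L-1}\eta_l\gamma_l\Big)+\Lambda\lesssim n\Gamma_n(P)+\log n .
\]
For $s=0$ it is $\lesssim\log n$. Apply \eqref{eq:regret} to the three states with first component $P$. Each of the following then holds with probability at least $1-\delta$:
\begin{align}
\Big|\sum_t\{Pf_t-\theta(P)\}\Big|&\lesssim n\Gamma_n(P)+\log n\,\log(2/\delta),\label{eq:drift}\\
\sum_t\|f_t-f_P\|_P^2&\lesssim n\rho_n(P)^2+\log n\,\log(2/\delta).\label{eq:ifn}
\end{align}
Write
\[
n\{\hat\theta-\theta(P)-\Pn D_P\}=\sum_t\{Pf_t-\theta(P)\}+\sum_t\{(f_t-f_P)(O_t)-P(f_t-f_P)\}.
\]
Integrating the tail bound \eqref{eq:drift} shows that the first sum has $L_2$ norm $\lesssim n\Gamma_n(P)+\log n$. The second sum is a martingale. By \eqref{eq:ifn}, its second moment is $\lesssim n\rho_n(P)^2+\log n$. This proves \eqref{eq:main}.

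For \eqref{eq:tail}, use \eqref{eq:drift} with $\delta/2$, and apply the Azuma--Hoeffding inequality to $\sum_t\{f_t(O_t)-Pf_t\}$. Its increments lie in predictable intervals of length $2B$.

Finally, \eqref{eq:ifn} shows that $n^{-1}\sum_t(f_t-f_P)^2(O_t)\to0$ in mean. If $\Gamma_n(P)\to0$, then $\hat\theta$ is consistent, and the law of large numbers gives $\hat\sigma^2\to PD_P^2$.\qed

\subsection{Corollary~\ref{cor}}

We may take $N$ to be nonincreasing. For each working model, list in order its covers at accuracies $2^{-1},2^{-2},\dots$, and interleave the $k$ lists. The covers at accuracy $2^{-i}$ are among the first $k\,i\,N(2^{-i})$ flats. Put $H_i=\log_2\{k\,i\,N(2^{-i})\}$, and let $\bar e_l$ be the supremum of $e_l(P)$ over the union. Then $\bar e_l\le2^{-i}$ whenever $2^l\ge H_i$. By \eqref{eq:dudley},
\[
\sum_l2^{l/2}\bar e_l\le\sum_{i\ge0}2^{-i}\sum_{l:\,2^l<H_{i+1}}2^{l/2}\le4\sum_{i\ge0}2^{-i}H_{i+1}^{1/2}<\infty .
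\]
Uniformly on the union, $n^{1/2}\Gamma_n(P)\le\sum_l2^{l/2}\min(\gamma_l,\bar e_l)$, which tends to zero by dominated convergence. Properties (a) and (b) follow from Theorem~\ref{theo:est}, since $\rho_n\le1$ and $\rho_n(P)\to0$.\qed

\subsection{Theorem~\ref{theo:car}}

Here constants depend only on $\sigma$ and $B_0$. The density of $P_{Q,g}$ is $\bar qg$, where $\bar q=E_R(pq\mid O)>0$. On $\{\Delta=1\}$ we have $\bar q=pq$.

\emph{Identification.} Let $P=P_{Q,g}$, $P'=P_{Q',g'}$ and $\epsilon=h(P,P')$. The average $g^\circ=(g+g')/2$ is a mechanism in the model, and $(gg')^{1/2}\le g^\circ$. Hence
\[
\epsilon^2\ge h^2(P_{Q,g^\circ},P_{Q',g^\circ})\ge\tfrac12E_R\big[\Delta g^\circ\{(pq)^{1/2}-(p'q')^{1/2}\}^2\big]\ge\sigma h^2(Q,Q').
\]
Also $h(P_{Q',g},P)\le h(Q,Q')$, so $h(P_{Q',g},P')\lesssim\epsilon$. In particular, $P$ determines $(Q,g)$.

\emph{Smoothness.} Put $\varphi=\varphi_P$, $f=A_Q\varphi$ and $\tilde f=A_{Q'}\varphi$. The joint distributions of $(X,O)$ under $(Q,g')$ and $(Q',g')$ are at distance $h(Q,Q')$. Those under $(Q',g)$ and $(Q',g')$ are at distance $h(P_{Q',g},P')$. Thus \eqref{eq:H2} gives
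\begin{equation}\label{eq:car}
\|f-\tilde f\|_{P'}\lesssim\epsilon,\qquad\|(B_{g'}-B_g)f\|_{Q'}\lesssim\epsilon .
\end{equation}
Since $B_gf=Y$, we have $\theta(P')=P_{Q',g}f$. Moreover, $P_{Q',g}\tilde f=Q'\varphi=P'\tilde f$. Therefore
\[
P'f-\theta(P')=(P'-P_{Q',g})(f-\tilde f),
\]
which is $\lesssim\epsilon^2$ in absolute value by \eqref{eq:H1} and \eqref{eq:car}. Next,
\[
B_{g'}A_{Q'}(\varphi-\varphi_{P'})=B_{g'}(\tilde f-f)+(B_{g'}-B_g)f .
\]
The inverse of $B_{g'}A_{Q'}$ has norm at most $1/\sigma$ on $L_2(Q')$, so $\|\varphi-\varphi_{P'}\|_{Q'}\lesssim\epsilon$. Since $f_P-f_{P'}=(f-\tilde f)+A_{Q'}(\varphi-\varphi_{P'})$, we get $\|f_P-f_{P'}\|_{P'}\lesssim\epsilon$. This proves Condition~\ref{c:smooth}.

\emph{Flats.} For fixed $g$, both $P_{Q,g}$ and $\theta$ are linear in $Q$, which ranges over a convex set. For fixed $q$, the mixture with weights $s_i$ of the distributions given by $(p_i,q,g_i)$ is given by $(p,q,g)$, where $p=\sum_is_ip_i$ and $g=\sum_is_ip_ig_i/p$. This $g$ is a mechanism in the model, and $\theta$ is linear in $p$. So both kinds of fibre are flats, and Corollary~\ref{cor} applies.

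\emph{Case (a).} Let $\mathcal F_t$ be the full-data history up to time $t\le t_0$, where $t_0$ is the end of follow-up. Let $1/K_t$ be the probability, given $X$, of remaining uncensored beyond $t$, with $K_{0-}=1$. On complete cases $f_P=\varphi_P$, and the standard formula for the efficient influence function \citep[Chapter 3]{vdlrobins2003} reads
\[
\varphi_P=K_{t_0}Y-\int_{[0,t_0]}E_Q(Y\mid\mathcal F_t)\,dK_t .
\]
Both terms lie in $[0,1/\sigma]$, so $|\varphi_P|\le1/\sigma$.

\emph{Case (b).} For $S\subset\{1,\dots,d\}$, write $E_S=E_Q(\cdot\mid W,X_S)$. Let $g_S(W,X_S)$ be the probability of the pattern $S$ given $X$. The equation for $\varphi=\varphi_P$ is $\sum_Sg_SE_S\varphi=Y$.

For $U\subset\{1,\dots,d\}$ put $n_U=(E_U\varphi^2)^{1/2}$, which is finite almost surely. Multiply the equation by $\varphi$ and apply $E_U$. A term with $S\supseteq U$ equals $E_U\{g_S(E_S\varphi)^2\}\ge0$, and the term of the complete pattern is at least $\sigma n_U^2$. By the Cauchy--Schwarz inequality,
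\[
\sigma n_U^2\le n_U+n_U\sum_{S\not\supseteq U}\{E_U(E_S\varphi)^2\}^{1/2}.
\]
The conditional densities of $X_{S\setminus U}$ given $(W,X_U)$ and given $(W,X_{S\cap U})$ both lie in $[c^{-2},c^2]$. Hence
\[
E_U(E_S\varphi)^2\le c^4E_{S\cap U}(E_S\varphi)^2\le c^4n_{S\cap U}^2 ,
\]
and so $\sigma n_U\le1+c^2\sum_{S\not\supseteq U}n_{S\cap U}$. In this sum $S\cap U$ is a proper subset of $U$, and the sum is empty when $U=\emptyset$. Induction on $|U|$ bounds every $n_U$ by a constant depending only on $\sigma$, $c$ and $d$. For $U=\{1,\dots,d\}$ we have $n_U=|\varphi|$.\qed

\end{document}
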